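\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,esint,a4}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T^2}
\newcommand{\Sym}{\mathbb S}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dx}{\,\mathrm dx}
\newcommand{\dt}{\,\mathrm dt}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator*{\osc}{osc}

\title{Global regularity for planar Prandtl--Eyring fluids\\ and other flows with nearly linear growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the solutions of the Prandtl--Eyring system
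\[
u_t+(u\cdot\nabla)u-\dive\Big(\frac{\arsinh|Du|}{|Du|}\,Du\Big)+\nabla\pi=f,\qquad \dive u=0,
\]
on the two-dimensional torus are unique and smooth for all positive times, for every initial velocity in $W^{1,2}$ and every smooth force. Here $Du$ is the symmetric gradient, and no smallness is assumed. The system is the limit case $p=1$ of the power law models. In this limit the enstrophy is critical for the scaling and the ellipticity ratio is unbounded. The result holds for a class of monotone stress laws that need be neither isotropic nor of potential type.
\end{abstract}

\section{Introduction}

{\it The resistance arising from the want of lubricity in the parts of a fluid is, c\ae teris paribus, proportional to the velocity with which the parts of the fluid are separated from each other.}

\vspace{4mm}

This hypothesis, from the second book of Newton's {\it Principia}, leads to the Navier--Stokes equations. Since the works of Leray \cite{Leray} and Ladyzhenskaya \cite{Lady} it has been known that their planar solutions stay smooth for all times. Many fluids, lubricants and polymer melts among them, do not obey Newton's hypothesis, because their viscosity decreases as the shear rate grows. Their motion is described by
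\begin{equation}\label{NS}
u_t+(u\cdot\nabla)u-\dive S(Du)+\nabla\pi=f,\qquad \dive u=0,\qquad u(\cdot,0)=u_0,
\end{equation}
where $u$ is the velocity, $\pi$ the pressure, $Du=\frac12(\nabla u+\nabla u^T)$ the rate of strain and $S$ a nonlinear stress law. We consider \eqref{NS} on the torus $\T=\R^2/\mathbb Z^2$, and we ask how far the viscosity may degenerate without loss of global regularity.

The question has been studied mostly for the power laws
\begin{equation}\label{power}
S(\xi)=(1+|\xi|^2)^{\frac{p-2}{2}}\xi,\qquad p>1.
\end{equation}
Global periodic solutions with integrable second derivatives exist for every $p>1$, see \cite{MNRR}. To bound the velocity gradient is harder, since \eqref{NS} is a quasilinear system without a maximum principle. For laws with quadratic potential, regularity is due to Seregin \cite{Seregin}, after the work of Ne\v cas and \v Sver\'ak \cite{NSv} on planar parabolic systems. Kaplick\'y, M\'alek and Star\'a \cite{KMS} proved the H\"older continuity of $\nabla u$ for periodic shear thinning flows under the condition
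\[
p>\tfrac43 ,
\]
and theirs is the closest earlier result that we know of. We refer to \cite{Kap,MT} for bounded domains, to \cite{FrS2} for parabolic systems with $p$-growth but without pressure and convection, and to \cite{CKK} for recent short time results.

At the end of the scale \eqref{power} lies the law that Prandtl \cite{Prandtl} and Eyring \cite{Eyring} derived from molecular considerations. With the physical constants set equal to one, it reads
\begin{equation}\label{PE}
S(\xi)=\frac{\arsinh|\xi|}{|\xi|}\,\xi .
\end{equation}
Its potential behaves like $|\xi|\log(1+|\xi|)$, so it has nearly linear growth. For steady planar flows, Fuchs and Seregin \cite{FuS,FuSbook} proved regularity when convection is neglected (see also \cite{FrS1}), and Breit, Diening and Fuchs \cite{BDF} constructed weak solutions when it is not. As far as we know, global regularity for the evolution problem \eqref{NS}, \eqref{PE} has remained open. The aim of this paper is to prove it.

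Two difficulties appear at \eqref{PE} that are absent for every $p>1$. The first is that the problem becomes critical. For the homogeneous law $|\xi|^{p-2}\xi$ with $1\le p\le2$, the unforced system in the plane is invariant under
\[
u(x,t)\mapsto R^{\theta}u(Rx,R^{1+\theta}t),\qquad \theta=\frac{p-1}{3-p}.
\]
The two quantities that energy methods can reach are $\|\nabla u\|_{L^2}$ and $\|u_t\|_{L^2}$. Both are subcritical if $p>1$, and both are scale invariant if $p=1$. The second difficulty is that the ellipticity is not uniform. The ratio between the largest and the smallest eigenvalue of $S'(\xi)$ is bounded for \eqref{power}, whereas for \eqref{PE} it grows like $\log|\xi|$.

Logarithmic ellipticity ratios have received much attention in the scalar Calculus of Variations, see \cite{DM,DDH} and their references. Our starting point is an idea of Eleuteri and Passarelli di Napoli \cite{EP} (see also \cite{EP2}), who proved Lipschitz bounds for scalar minimizers with nearly linear growth and Orlicz--Sobolev coefficients. They suppose that the gradient is bounded by an unknown number $M$, and split the critical term of the Caccioppoli inequality at a level that depends on $M$. A logarithmic surplus of integrability makes the upper part so small that the Sobolev or the Trudinger inequality absorbs it. The lower part costs a factor $\exp(C\log^{\theta}M)$ with $\theta<1$. This is less than any power of $M$, so it can be reabsorbed at the end. We shall use this mechanism with $u_t$ in the role of the coefficient. The surplus of integrability, which is a hypothesis in \cite{EP}, must here be extracted from the equation.

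Let us state our assumptions. We denote by $\Sym$ the space of symmetric $2\times2$ matrices, and we fix a function $a:[0,\infty)\to(0,\infty)$ such that
\[
a(s)\ \text{ is nonincreasing},\qquad (1+s)\,a(s)\ \text{ is nondecreasing}. \tag{S1}
\]
We put $\lambda=a(0)$. The stress law $S\in C^1(\Sym;\Sym)$ is required to satisfy the ellipticity condition
\[
S'(\xi)\zeta:\zeta\ \ge\ a(|\xi|)\,|\zeta|^2 \tag{S2}
\]
and the growth conditions
\[
|S'(\xi)|\le\Lambda\,a(|\xi|)\log^{\kappa}(e+|\xi|), \tag{S3}
\]
\[
|S(\xi)|\le\Lambda\,|\xi|\,\min\big\{1,\ a(|\xi|)\log^{\kappa}(e+|\xi|)\big\}, \tag{S4}
\]
for all $\xi,\zeta\in\Sym$, with constants
\[
\Lambda>0,\qquad 1\le\kappa<2 .
\]
The law \eqref{PE} is of class $C^\infty$, and the eigenvalues of its derivative are $(1+|\xi|^2)^{-1/2}$ and $\arsinh|\xi|/|\xi|$. Hence it satisfies (S1)--(S4) with $a(s)=(1+s)^{-1}$ and $\kappa=1$. The assumptions also hold for the gradient of $|\xi|\log(1+|\xi|)$, and for \eqref{power} with $1<p\le2$.

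We write $W^{1,2}_\sigma$ for the space of divergence free fields in $W^{1,2}(\T;\R^2)$ with zero mean. The force $f$ is always smooth on $\T\times[0,\infty)$, with zero mean at each time. Nonzero means can be removed by passing to a moving frame.

\begin{definition}\label{def}
A \textit{weak solution} of \eqref{NS} is a field $u$, belonging to $L^\infty(0,T;W^{1,2}_\sigma)\cap C([0,T];L^2)$ for every $T>0$, such that $u(0)=u_0$ and
\[
\frac{\mathrm d}{\mathrm dt}\int_{\T}u\cdot\varphi\dx+\int_{\T}\big(S(Du)-u\otimes u\big):D\varphi\dx=\int_{\T}f\cdot\varphi\dx
\]
in the sense of distributions on $(0,\infty)$, for every $\varphi\in W^{1,2}_\sigma$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Assume {\rm (S1)--(S4)} and let $u_0\in W^{1,2}_\sigma$. Then \eqref{NS} has exactly one weak solution $u$. Its gradient is locally H\"older continuous in $\T\times(0,\infty)$, and for $0<\tau<T$
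\begin{equation}\label{estmain}
\sup_{\tau\le t\le T}\|\nabla u(t)\|_{C^{0,\beta}(\T)}\le C,
\end{equation}
where $\beta\in(0,1)$ and $C$ depend only on $\lambda,\Lambda,\kappa,\tau,T$, $\|\nabla u_0\|_{L^2}$ and $\|f\|_{C^1(\T\times[0,T])}$. Moreover:
\begin{itemize}
\item[{\rm (i)}] if $S\in C^\infty$, as for the Prandtl--Eyring law \eqref{PE}, then $u\in C^\infty(\T\times(0,\infty))$, and $u$ is smooth up to $t=0$ when $u_0$ is smooth;
\item[{\rm (ii)}] if $f=0$, then $\|\nabla u(t)\|_{L^\infty}$ decays exponentially as $t\to\infty$.
\end{itemize}
\end{theorem}

The theorem follows by approximation from an a priori estimate for smooth solutions. We obtain this estimate in four steps, in which $M$ stands for the supremum of $1+|Du|$.

In Section \ref{sec3} we bound the two critical norms $\|\nabla u\|_{L^2}$ and $\|u_t\|_{L^2}$. In Section \ref{sec4} we show that these bounds, however large, imply
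\begin{equation}\label{intro1}
\big|\{1+|Du|>k\}\big|\le C\exp(-c\log^2k).
\end{equation}
This takes us below the critical scaling, and its proof does not involve the ellipticity ratio. In Section \ref{sec5} we bound $u_t$ in $L^{2/(1-\delta)}$, where $\delta\approx\log^{-\kappa}(e+M)$. The usual linear theory sees the ratio between the largest and the smallest viscosity in the whole flow, which is of order $M$. We localize in time only, and this lets us work with the pointwise ratio instead. In Section \ref{sec6} we apply the splitting of \cite{EP}. The exponent $2$ in \eqref{intro1} prevails over $\kappa$, and a hole filling argument leads to an inequality of the type
\[
M\le C\,M^{1/2}\exp\big(C\log^{\theta}(e+M)\big),\qquad \frac\kappa2<\theta<1,
\]
which bounds $M$.

The plan of improving the integrability of $u_t$ and then arguing at a fixed time comes from \cite{NSv}. It is also followed in \cite{KMS}, where the dependence on a bound for the shear rate is tracked as well. The new ingredients are Theorem \ref{thmexp} and Proposition \ref{propvt}. Periodicity is used in an essential way, and we make no claim about no-slip walls or about laws with bounded stress.

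\section{Preliminaries and notations}

The letters $C$ and $c$ stand for positive constants that can change from one occurrence to the next. Integrals without a domain are taken over $\T$, and $\|\cdot\|_p$ is the norm of $L^p(\T)$. Functions on $\T$ are identified with periodic functions on $\R^2$. For $0<r\le1$, $Q_r(x)$ is the open square with center $x$ and sides of length $r$ parallel to the axes, and
\[
z_r(x)=\fint_{Q_r(x)}z(y)\dd y .
\]
The next lemma is \cite[Lemma 6.1]{Giusti}, with the variable reversed.

\begin{lemma}\label{iter}
Let $\phi:[s_1,s_2]\to[0,\infty)$ be bounded and let $A,\gamma>0$. If
\[
\phi(t_2)\le\tfrac12\phi(t_1)+A(t_2-t_1)^{-\gamma}\qquad\text{whenever } s_1\le t_1<t_2\le s_2,
\]
then $\phi(s_2)\le C(\gamma)A(s_2-s_1)^{-\gamma}$.
\end{lemma}

\subsection{Some background material on Sobolev functions}

Let $z$ be a vector field on $\T$ with zero mean, and let $U\ge1$ be a function. The inequalities of Sobolev, Korn and H\"older give
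\begin{equation}\label{korn}
\|z\|_4^2\le C\|Dz\|_{4/3}^2\le C\,\|U\|_2\int\frac{|Dz|^2}{U}\dx .
\end{equation}
We also have $|\nabla^2z|\le C|\nabla Dz|$ pointwise, since $\partial_i\partial_jz_l=\partial_i(Dz)_{jl}+\partial_j(Dz)_{il}-\partial_l(Dz)_{ij}$.

We use Trudinger's inequality \cite{Tru} through two standard consequences. For $z\in W^{1,2}(\T)$, $b>0$, $0<r\le1$ and $p\ge2$,
\begin{equation}\label{trud}
\fint_{Q_r(x)}e^{b|z(y)-z_r(x)|}\dd y\le Ce^{Cb^2\|\nabla z\|_2^2},\qquad \|z\|_p^2\le Cp\,\|z\|_{W^{1,2}}^2 ,
\end{equation}
with an absolute constant $C$.

For $z\ge0$ we denote by $z^*$ its nonincreasing rearrangement on $(0,1)$. We recall the Hardy--Littlewood inequality $\int z_1z_2\dx\le\int_0^1z_1^*z_2^*\dd s$, and the identity $\int_0^sz^*=\sup_{|E|=s}\int_Ez\dx$.

Finally, with $\hat z(\nu)$, $\nu\in\mathbb Z^2$, the Fourier coefficients of $z$, we set
\[
\Phi_j(z)=\sum_{\nu}\min\{|\nu|,2^j\}^2\,|\hat z(\nu)|^2,\qquad j=0,1,2,\dots
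\]
Clearly $\Phi_j(z)\le\|\nabla z\|_2^2$. The second estimate below is a variant of the Brezis--Gallouet inequality \cite{BG}.

\begin{lemma}\label{fourier}
Let $z\in L^2(\T)$, let $j\ge0$ be an integer and $r=2^{-j}$. Then
\begin{equation}\label{four1}
c\,\|z-z_r\|_2^2\le r^2\Phi_j(z)\le C\big(\|z\|_2^2-\|z_r\|_2^2\big),
\end{equation}
and, for every integer $0\le i<j$,
\begin{equation}\label{four2}
\|z_{2^{-j}}-z_{2^{-i}}\|_\infty^2\le C\,(j-i)\,\Phi_j(z).
\end{equation}
\end{lemma}

\begin{proof}
We have $\widehat{z_r}(\nu)=\chi(r\nu)\hat z(\nu)$, where $\chi(y)=\prod_{l=1}^2\frac{\sin\pi y_l}{\pi y_l}$ satisfies
\[
|1-\chi(y)|\le C\min\{1,|y|\},\qquad 1-\chi(y)^2\ge c\min\{1,|y|\}^2 .
\]
This gives \eqref{four1}. By the Cauchy--Schwarz inequality, the left hand side of \eqref{four2} is at most
\[
\Phi_j(z)\sum_{\nu\ne0}\frac{|\chi(2^{-j}\nu)-\chi(2^{-i}\nu)|^2}{\min\{|\nu|,2^j\}^2}.
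\]
There are at most $C4^i$ terms with $|\nu|\le2^i$, each bounded by $C4^{-i}$. The terms with $2^i<|\nu|\le2^j$ are bounded by $4|\nu|^{-2}$, so their sum is at most $C(j-i)$. The remaining terms add up to at most $4$, because $\sum_\nu\chi(\rho\nu)^2=\rho^{-2}$ for $0<\rho\le1$ by Parseval's identity.
\end{proof}

\subsection{Some elementary inequalities}

Let $U\ge1$ and $k>0$. Splitting $U$ at the level $k$, we find
\[
\int U|z|^2\dx\le k\|z\|_2^2+\Big(\int_{\{U>k\}}U^2\dx\Big)^{\frac12}\|z\|_4^2\le k\|z\|_2^2+\big(k^{-1}\|U\|_3^3\big)^{\frac12}\|z\|_4^2 .
\]
Therefore, for every $\varepsilon>0$,
\begin{equation}\label{split}
\int U|z|^2\dx\le\varepsilon\|z\|_4^2+\varepsilon^{-2}\|U\|_3^3\,\|z\|_2^2 .
\end{equation}
Next, for $X,Y\ge0$,
\begin{equation}\label{young}
XY\le\frac\lambda2X\log(1+X)+\frac2\lambda Y^2e^{2Y/\lambda}.
\end{equation}
Indeed, either $Y\le\frac\lambda2\log(1+X)$, or $X<e^{2Y/\lambda}-1\le\frac{2Y}{\lambda}e^{2Y/\lambda}$.

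Assumption (S1) implies that
\begin{equation}\label{propa}
\frac{\lambda}{1+s}\le a(s)\le\lambda,\qquad a(s/2)\le2a(s),\qquad s\,a(s)\ \text{ is nondecreasing}.
\end{equation}

\begin{lemma}\label{mono}
Assume {\rm (S1)} and {\rm (S2)}. For $\xi,\xi'\in\Sym$ set $\mu=1+\min\{|\xi|,|\xi'|\}$ and $X=|\xi-\xi'|/\mu$. Then
\[
\big(S(\xi)-S(\xi')\big):(\xi-\xi')\ \ge\ \lambda\,\mu X\log(1+X)\ \ge\ \lambda\Big(\sqrt{1+|\xi|}-\sqrt{1+|\xi'|}\Big)^2 .
\]
\end{lemma}

\begin{proof}
We may suppose $|\xi'|\le|\xi|$. Then $1+|\xi'+\theta(\xi-\xi')|\le\mu(1+\theta X)$ for $0\le\theta\le1$. By (S2) and \eqref{propa}, the left hand side is at least
\[
\lambda\mu X^2\int_0^1\frac{\mathrm d\theta}{1+\theta X}=\lambda\mu X\log(1+X).
\]
The second inequality follows from $(\sqrt{1+X}-1)^2\le X^2/(1+X)\le X\log(1+X)$.
\end{proof}

In the next lemma the curve may join very small and very large matrices. Even so, only a logarithm is lost.

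\begin{lemma}\label{curve}
Assume {\rm (S1)}, {\rm (S3)} and {\rm (S4)}. Let $\xi:[t',t'']\to\Sym$ be a $C^1$ curve with $|\xi|\le M$. Then
\[
\osc_{[t',t'']}S(\xi)\cdot\int_{t'}^{t''}|\dot\xi|\dt\le4\Lambda\log^\kappa(e+M)\Big(\int_{t'}^{t''}a(|\xi|)^{\frac12}|\dot\xi|\dt\Big)^2 .
\]
\end{lemma}

\begin{proof}
Put $s=\max|\xi|$, $\ell=\int_{t'}^{t''}|\dot\xi|\dt$ and $L=\log^\kappa(e+M)$. If $\ell\le s/2$, then $|\xi|\ge s/2$ along the curve, and (S3) and \eqref{propa} give $\osc S(\xi)\le2\Lambda La(s)\ell$. If $\ell>s/2$, then (S4) and \eqref{propa} give $\osc S(\xi)\le2\Lambda La(s)s\le4\Lambda La(s)\ell$. In both cases the left hand side is at most $4\Lambda La(s)\ell^2$. It remains to note that $a(s)\le a(|\xi(t)|)$ for every $t$.
\end{proof}

\section{A higher differentiability result}\label{sec3}

In Sections \ref{sec3}--\ref{sec6} the law $S$ is smooth and satisfies (S1)--(S4). Except in Theorem \ref{thmexp}, $u$ is a smooth solution of \eqref{NS} on $\T\times[0,T]$ with zero mean. By the \textit{data} we mean $\lambda,\Lambda,\kappa$ and upper bounds for $T$, $\|\nabla u_0\|_2$ and $\|f\|_{C^1(\T\times[0,T])}$. We write
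\begin{equation}\label{not}
V=1+|Du|,\qquad w=V^{1/2},\qquad v=u_t,
\end{equation}
\[
I(t)=\int a(|Du|)|\nabla Du|^2\dx,\qquad J(t)=\int a(|Du|)|Dv|^2\dx .
\]
By \eqref{propa},
\begin{equation}\label{gradw}
|\nabla w|^2\le\frac{|\nabla Du|^2}{4V}\le\frac1{4\lambda}\,a(|Du|)|\nabla Du|^2\qquad\text{a.e.}
\end{equation}
The test functions in the following proof are the usual ones for power law fluids, see \cite{MNRR,KMS}.

\begin{lemma}\label{energy}
There is a constant $C$, depending only on the data, such that
\begin{equation}\label{en1}
\sup_{0\le t\le T}\|\nabla u\|_2^2+\int_0^T\big(I+\|V\|_3^3\big)\dt\le C,
\end{equation}
\begin{equation}\label{en2}
\sup_{0\le t\le T}t^2\|v\|_2^2+\int_0^Tt^2J\dt\le C,
\end{equation}
and such that, at every time,
\begin{equation}\label{en3}
\|v\|_4^2+\|Dv\|_{4/3}^2\le CJ,\qquad \frac{\mathrm d}{\mathrm dt}\|v\|_2^2+J\le C\|V\|_3^3\big(1+\|v\|_2^2\big).
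\end{equation}
\end{lemma}

\begin{proof}
We test \eqref{NS} with $-\Delta u$. Periodic divergence free fields in the plane satisfy $\int(u\cdot\nabla)u\cdot\Delta u\dx=0$, so (S2) yields
\begin{equation}\label{enstrophy}
\frac12\frac{\mathrm d}{\mathrm dt}\|\nabla u\|_2^2+I\le\|\nabla f\|_2\|\nabla u\|_2 .
\end{equation}
This bounds $\|\nabla u\|_2$ and $\int_0^TI\dt$. By the Gagliardo--Nirenberg inequality and \eqref{gradw},
\[
\|V\|_3^3=\|w\|_6^6\le C\|w\|_4^4\|w\|_{W^{1,2}}^2\le C(1+I),
\]
and \eqref{en1} follows. The first inequality in \eqref{en3} is \eqref{korn} with $U=V$.

We now differentiate \eqref{NS} in time and test with $v$. Since $\int(u\cdot\nabla)v\cdot v\dx=0$ and $(v\cdot\nabla)u\cdot v=Du:v\otimes v$, we obtain
\[
\frac12\frac{\mathrm d}{\mathrm dt}\|v\|_2^2+J\le\int V|v|^2\dx+C\|v\|_2 .
\]
Using \eqref{split} with $\varepsilon$ so small that $\varepsilon\|v\|_4^2\le J/2$, and recalling that $V\ge1$, we get the second inequality in \eqref{en3}.

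Finally we test \eqref{NS} with $v$. By (S4) we have $|S(Du)|^2\le Ca(|Du|)V^3$, and by \eqref{en1} we have $\|u\otimes u\|_4\le C$. Hence
\[
\|v\|_2^2=\int\big(u\otimes u-S(Du)\big):Dv\dx+\int f\cdot v\dx\le C\|V\|_3^{3/2}J^{1/2}.
\]
Thus $2t\|v\|_2^2\le\frac12t^2J+C\|V\|_3^3$, and \eqref{en3} implies
\[
\frac{\mathrm d}{\mathrm dt}\big(t^2\|v\|_2^2\big)+\frac12t^2J\le C\|V\|_3^3\big(1+t^2\|v\|_2^2\big).
\]
Gronwall's lemma and \eqref{en1} give \eqref{en2}.
\end{proof}

\section{An exponential integrability result}\label{sec4}

This section deals with the steady system. For the law \eqref{PE}, the next theorem says that a force in $L^2$ produces a stress with the exponential integrability of a $W^{1,2}$ function.

\begin{theorem}\label{thmexp}
Assume {\rm (S1)} and {\rm (S2)}. Let $u$ be a smooth divergence free solution of
\begin{equation}\label{steady}
(u\cdot\nabla)u-\dive S(Du)+\nabla\pi=g\qquad\text{in }\T,
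\end{equation}
with $\|\nabla u\|_2+\|g\|_2\le N$. Then $V=1+|Du|$ satisfies
\begin{equation}\label{tail}
|\{V>k\}|\le C\exp(-c\log^2k)\qquad\text{for every }k\ge1,
\end{equation}
where $C$ and $c$ depend only on $\lambda$ and $N$.
\end{theorem}

\begin{proof}
We keep the notation $w=V^{1/2}$. For integers $j\ge0$ we define $W_j>0$ by
\[
W_j^2=4^j\int_0^{4^{-j}}V^*\dd s=\sup_{|E|=4^{-j}}\fint_Ew^2\dx .
\]
Then $1\le W_0\le C$ and $W_j\le W_{j+1}\le2W_j$. We shall prove that $W_j\le Ce^{C\sqrt j}$.

\medskip
\noindent\textit{Step 1. An energy inequality at the scale $r$.}
By \eqref{steady}, $g$ has zero mean. The symmetric matrix field $G=-2D(\Delta^{-1}g)$ satisfies $\|\nabla G\|_2\le2N$, and $\int g\cdot\varphi\dx=\int G:D\varphi\dx$ when $\dive\varphi=0$. For such $\varphi$, therefore,
\begin{equation}\label{weaksteady}
\int S(Du):D\varphi\dx=\int G:D\varphi\dx+\int u\otimes u:D\varphi\dx .
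\end{equation}
Fix $r=2^{-j}$. Given a function $z$ of one point and a function $\Psi$ of two points, we write
\[
[z](y,y')=z(y)-z(y'),\qquad \langle\Psi\rangle(x)=\fint_{Q_r(x)}\fint_{Q_r(x)}\Psi(y,y')\dd y\dd y' .
\]
For matrix fields $A,B$ we have $\langle[A]:[B]\rangle=2(A:B)_r-2A_r:B_r$, and hence
\[
2\int A:\big(B-(B_r)_r\big)\dx=\int\langle[A]:[B]\rangle\dx .
\]
We take $\varphi=2(u-(u_r)_r)$ in \eqref{weaksteady}. The convective term is handled as in Constantin, E and Titi \cite{CET}. Since $\int u\otimes u:Du\dx=\int u_r\otimes u_r:Du_r\dx=0$, it equals
\[
-2\int\big((u\otimes u)_r-u_r\otimes u_r\big):Du_r\dx=-\int\langle[u]\otimes[u]\rangle:Du_r\dx .
\]
As $|Du_r|\le V_r$, we arrive at
\[
\int\big\langle[S(Du)]:[Du]\big\rangle\dx\le\int\big\langle|[G]|\,|[Du]|\big\rangle\dx+\int V_r\,\big\langle|[u]|^2\big\rangle\dx .
\]
Let $\mu(y,y')=\min\{V(y),V(y')\}$, $X=|[Du]|/\mu$ and $Y=|[G]|$. By Lemma \ref{mono}, the left hand side is at least $\lambda\int\langle\mu X\log(1+X)\rangle\dx$. The first term on the right is $\int\langle\mu XY\rangle\dx$, and we estimate it by \eqref{young}. After absorbing, the second inequality of Lemma \ref{mono} gives
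\begin{equation}\label{scale}
\int\big\langle|[w]|^2\big\rangle\dx\le C\int\big\langle\mu Y^2e^{2Y/\lambda}\big\rangle\dx+C\int V_r\,\big\langle|[u]|^2\big\rangle\dx .
\end{equation}

\medskip
\noindent\textit{Step 2. The right hand side is controlled by $W_0,\dots,W_j$.}
The weight $\mu$ is a minimum, so $\mu^2\le V(y)V(y')$ and $\langle\mu^2\rangle^{1/2}\le V_r$. By H\"older's inequality and \eqref{trud},
\[
\big\langle\mu Y^2e^{2Y/\lambda}\big\rangle\le\langle\mu^2\rangle^{\frac12}\,\langle Y^8\rangle^{\frac14}\,\big\langle e^{8Y/\lambda}\big\rangle^{\frac14}\le C\,V_r\,\langle Y^8\rangle^{\frac14}.
\]
The Sobolev--Poincar\'e inequality with exponents $8/5$ and $8$ yields
\[
\langle Y^8\rangle^{\frac14}+\big\langle|[u]|^2\big\rangle\le Cr^2B(x,r),\qquad B(x,r)=\Big(\fint_{Q_r(x)}\big(|\nabla G|+|\nabla u|\big)^{\frac85}\dd y\Big)^{\frac54}.
\]
The left hand side of \eqref{scale} equals $2(\|w\|_2^2-\|w_r\|_2^2)$. Hence \eqref{four1} implies
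\[
\Phi_j(w)\le C\int V_r(x)B(x,r)\dx .
\]
Let $H(y)$ be the supremum of $B(x,\rho)$ over all the squares $Q_\rho(x)$, $\rho\le1$, that contain $y$. The maximal theorem in $L^{5/4}$ gives $\|H\|_1\le C$. Since $H\ge B(x,r)$ on $Q_r(x)$, a set of measure $r^2$, we have
\[
B(x,r)\le\min\{H(y),H^*(r^2/4)\}\qquad\text{for every }y\in Q_r(x).
\]
By Fubini's theorem and the Hardy--Littlewood inequality,
\[
\Phi_j(w)\le C\int V\min\{H,H^*(4^{-j-1})\}\dd y\le C\int_0^1V^*(s)\min\{H^*(s),H^*(4^{-j-1})\}\dd s .
\]
We divide $(0,1)$ into the intervals $(4^{-i-1},4^{-i})$, $0\le i<j$, and $(0,4^{-j})$. This gives
\begin{equation}\label{upper}
\Phi_j(w)\le C\sum_{i=0}^jb_iW_i^2,\qquad b_i=4^{-i}H^*(4^{-i-1}),\qquad\sum_{i=0}^\infty b_i\le C\|H\|_1\le C .
\end{equation}

\medskip
\noindent\textit{Step 3. Counting the scales.}
By the definition of $W_j$,
\[
W_j\le\|w_{2^{-j}}\|_\infty+2^j\|w-w_{2^{-j}}\|_2,\qquad\|w_{2^{-i}}\|_\infty\le W_i .
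\]
Lemma \ref{fourier} then shows that
\begin{equation}\label{lower}
(W_j-W_i)^2\le C(j-i)\,\Phi_j(w)\qquad\text{for }0\le i<j .
\end{equation}
Fix $j$, and let $m\ge0$ be the largest integer such that $W_j\ge4^mW_0$. For $0\le n\le m$ let $j_n$ be the first index with $W_{j_n}\ge4^nW_0$. Then $W_{j_n}\le2\cdot4^nW_0$. It follows that $0=j_0<j_1<\dots<j_m\le j$, and that $W_{j_n}-W_{j_{n-1}}\ge\frac12\,4^nW_0$ for $n\ge1$. From \eqref{lower} and \eqref{upper} we get
\[
\sum_{n=1}^m\frac1{j_n-j_{n-1}}\le C\sum_{i=0}^\infty b_i\sum_{n:\ j_n\ge i}\frac{W_i^2}{16^nW_0^2}.
\]
If $j_n\ge i$, then $W_i\le2\cdot4^nW_0$. So the inner sum is geometric with terms not larger than $4$, and the right hand side is at most $C$. By the Cauchy--Schwarz inequality,
\[
m^2\le\sum_{n=1}^m(j_n-j_{n-1})\cdot\sum_{n=1}^m\frac1{j_n-j_{n-1}}\le Cj .
\]
Thus $W_j<4^{m+1}W_0\le Ce^{C\sqrt j}$. Since $V^*(4^{-j})\le W_j^2$, we conclude that $|\{V>Ce^{C\sqrt j}\}|\le4^{-j}$ for every $j\ge0$. This implies \eqref{tail}.
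\end{proof}

\begin{remark}\label{rem}
We return to the evolution problem, and fix $\tau\in(0,1]$ with $3\tau\le T$. From here to the end of Section \ref{sec6}, constants depend only on the data and on $\tau$. By Lemma \ref{energy}, Theorem \ref{thmexp} applies at every time $t\in[\tau,T]$, with $g=f-v$ and $N\le C$. Hence \eqref{tail} holds at these times, and in particular $\|V\|_4\le C$. The inequalities of Korn and Sobolev, together with \eqref{en2} and \eqref{en3}, then give
\begin{equation}\label{known}
\sup_{\tau\le t\le T}\big(\|\nabla u\|_4+\|u\|_\infty+\|v\|_2\big)+\int_\tau^TJ\dt\le C
\end{equation}
and
\begin{equation}\label{known2}
\frac{\mathrm d}{\mathrm dt}\|v\|_2^2+J\le C\qquad\text{on }[\tau,T].
\end{equation}
\end{remark}

\section{A Caccioppoli type inequality in time}\label{sec5}

We now improve the integrability of $v=u_t$. Fix times $\tau\le t_1<t_2\le T$ with $t_2-t_1\le1$, and set
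\begin{equation}\label{ML}
d=t_2-t_1,\qquad M=\sup_{t_1\le t\le T}\|V(t)\|_\infty,\qquad L=\log^\kappa(e+M).
\end{equation}
The constants below are independent of $t_1$, $t_2$ and $M$. The next lemma is a reverse H\"older inequality in the time variable alone. No cut-off in space is used, so the pressure does not appear. For related estimates on the time derivative in degenerate parabolic systems, see Frehse and Schwarzacher \cite{FrSch}.

\begin{lemma}\label{cacc}
Let $t_0\in[t_2,T]$ and $0<r\le d$, and put $z^r=\big(u(t_0)-u(t_0-r)\big)/r$. There is a constant $C_1\ge1$ such that
\begin{equation}\label{RH}
\|v(t_0)-z^r\|_2^2+\int_{t_0-r/2}^{t_0}J\dt\le C_1\,\frac Lr\Big(\int_{t_0-r}^{t_0}J^{\frac12}\dt\Big)^2+C_1r .
\end{equation}
\end{lemma}

\begin{proof}
Set $\Sigma=S(Du)-u\otimes u$ and
\[
\omega(x)=\osc_{[t_0-r,t_0]}\Sigma(x,\cdot),\qquad\ell(x)=\int_{t_0-r}^{t_0}|Dv(x,t)|\dt,\qquad\Theta=\frac Lr\Big(\int_{t_0-r}^{t_0}J^{\frac12}\dt\Big)^2+r .
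\]
We apply Lemma \ref{curve} to the curve $t\mapsto Du(x,t)$, and use the bound for $\|u\|_\infty$ in \eqref{known}. For every $x$ this gives
\[
\omega\,\ell\le4\Lambda L\Big(\int_{t_0-r}^{t_0}a(|Du|)^{\frac12}|Dv|\dt\Big)^2+C\int_{t_0-r}^{t_0}|v|\dt\int_{t_0-r}^{t_0}|Dv|\dt .
\]
We integrate over $\T$. For the first term we use Minkowski's inequality in $L^2$. For the second we use H\"older's inequality with exponents $4$ and $4/3$, and then \eqref{en3}. The outcome is
\begin{equation}\label{omegal}
\frac1r\int\omega\,\ell\dx\le C\Theta .
\end{equation}
Let $t,t'\in[t_0-r,t_0]$ and $\varphi\in W^{1,2}_\sigma$. Subtracting the equations at the times $t$ and $t'$, we see that
\begin{equation}\label{twotimes}
\Big|\int\big(v(t)-v(t')\big)\cdot\varphi\dx\Big|\le\int\omega\,|D\varphi|\dx+Cr\|\varphi\|_2 .
\end{equation}
The field $z^r$ is the time average of $v$ over $[t_0-r,t_0]$, so $|Dz^r|\le\ell/r$ and $\|z^r\|_2\le C$. The choice $\varphi=z^r$ in \eqref{twotimes} and \eqref{omegal} give
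\begin{equation}\label{cross}
\Big|\int\big(v(t)-v(t')\big)\cdot z^r\dx\Big|\le C\Theta .
\end{equation}
Next we choose $t'=t_0$ and $\varphi=v(t)-z^r$, and average with respect to $t$. Since $v-z^r$ has zero time average,
\begin{align*}
\fint_{t_0-r}^{t_0}\|v(t)-z^r\|_2^2\dt&=\fint_{t_0-r}^{t_0}\int\big(v(t)-v(t_0)\big)\cdot\big(v(t)-z^r\big)\dx\dt\\
&\le\frac2r\int\omega\,\ell\dx+Cr\le C\Theta .
\end{align*}
Hence there is $t'\in[t_0-r,t_0-r/2]$ with $\|v(t')-z^r\|_2^2\le C\Theta$. By \eqref{known2},
\[
\|v(t_0)\|_2^2+\int_{t'}^{t_0}J\dt\le\|v(t')\|_2^2+Cr ,
\]
which can be rewritten as
\[
\|v(t_0)-z^r\|_2^2+\int_{t'}^{t_0}J\dt\le\|v(t')-z^r\|_2^2-2\int\big(v(t_0)-v(t')\big)\cdot z^r\dx+Cr .
\]
By \eqref{cross} and the choice of $t'$, the right hand side is at most $C\Theta$.
\end{proof}

As in Gehring's lemma \cite{Gehring}, inequality \eqref{RH} improves itself. We need the exact dependence on $L$, so we give a direct argument.

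\begin{proposition}\label{propvt}
Let
\begin{equation}\label{delta}
\delta=\frac1{32\,C_1L},\qquad q=\frac2{1-\delta}.
\end{equation}
Then $\|v(t_0)\|_q^2\le Cd^{-4\delta}$ for every $t_0\in[t_2,T]$.
\end{proposition}

\begin{proof}
Put $\alpha=4\delta\le\frac18$ and $\phi(s)=J(t_0-s)$. We multiply \eqref{RH} by $\alpha r^{-1-\alpha}$ and integrate over $r\in(0,d)$. By Fubini's theorem and \eqref{known},
\[
\alpha\int_0^dr^{-1-\alpha}\int_0^{r/2}\phi\dd s\dd r=\int_0^d\big((2s)^{-\alpha}-d^{-\alpha}\big)_+\,\phi\dd s\ge\frac12\int_0^ds^{-\alpha}\phi\dd s-Cd^{-\alpha}.
\]
By Hardy's inequality,
\[
\int_0^dr^{-\alpha}\Big(\frac1r\int_0^r\phi^{\frac12}\dd s\Big)^2\dd r\le\int_0^d\Big(\frac1r\int_0^rs^{-\frac\alpha2}\phi^{\frac12}\dd s\Big)^2\dd r\le4\int_0^ds^{-\alpha}\phi\dd s .
\]
The last integral is finite because $u$ is smooth. Since $4\alpha C_1L=\frac12$, it cancels from the two sides, and we are left with
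\begin{equation}\label{approxv}
\alpha\int_0^dr^{-1-\alpha}\|v(t_0)-z^r\|_2^2\dd r\le Cd^{-\alpha}.
\end{equation}
By \eqref{en1} we have $\|\nabla z^r\|_2\le C/r$. Hence the Fourier coefficients $\hat v(\nu)$ of $v(t_0)$ satisfy
\[
\sum_{|\nu|>r^{-2}}|\hat v(\nu)|^2\le2\|v(t_0)-z^r\|_2^2+Cr^2 .
\]
Inserting this in \eqref{approxv} and exchanging the sum with the integral, we obtain
\[
\sum_\nu\big(|\nu|^{\alpha/2}-d^{-\alpha}\big)_+|\hat v(\nu)|^2\le Cd^{-\alpha}.
\]
Since $\|v(t_0)\|_2\le C$, this means that $\sum_\nu(1+|\nu|)^{2\delta}|\hat v(\nu)|^2\le Cd^{-4\delta}$. We conclude by the embedding $H^\delta(\T)\subset L^{2/(1-\delta)}(\T)$. Its norm is bounded uniformly for $0\le\delta\le\frac12$, by complex interpolation between the two endpoints.
\end{proof}

\section{The a priori estimate}\label{sec6}

We can now balance the decay \eqref{tail} against the small gain of integrability in Proposition \ref{propvt}.

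\begin{theorem}\label{apriori}
Let $S$ be smooth and satisfy {\rm (S1)--(S4)}. Let $u$ be a smooth solution of \eqref{NS} on $\T\times[0,T]$ with zero mean, and let $0<\tau\le\min\{1,T/3\}$. Then
\[
\sup_{3\tau\le t\le T}\|\nabla u(t)\|_{C^{0,\beta}(\T)}\le C,
\]
where $\beta\in(0,1)$ and $C$ depend only on the data and on $\tau$.
\end{theorem}

\begin{proof}
We use the notations \eqref{ML} and \eqref{delta}. In the first three steps we work at a fixed time $t_0\in[t_2,T]$, where we write the system as
\begin{equation}\label{stokes}
-\dive S(Du)+\nabla\pi=g,\qquad g=f-v-(u\cdot\nabla)u .
\end{equation}
Since $q\le4$, estimate \eqref{known} and Proposition \ref{propvt} give
\begin{equation}\label{g}
\|g\|_2\le C,\qquad\|g\|_q^2\le Cd^{-4\delta}.
\end{equation}

\medskip
\noindent\textit{Step 1. Splitting at a level that depends on $M$.}
Testing \eqref{stokes} with $-\Delta u$ and using \eqref{propa}, we get
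\[
I\le C\int|g|\,|\nabla Du|\dx\le C\Big(\int|g|^2V\dx\Big)^{\frac12}I^{\frac12},
\]
so that $I\le C\int|g|^2V\dx$. Following \cite{EP}, we split this integral at a level $k\ge1$, to be chosen. Since $\frac2q+\frac\delta2+\frac\delta2=1$, H\"older's inequality yields
\[
\int|g|^2V\dx\le k\|g\|_2^2+\|g\|_q^2\;|\{V>k\}|^{\frac\delta2}\;\|V\|_{2/\delta}.
\]
By \eqref{trud} and \eqref{gradw}, we have $\|V\|_{2/\delta}=\|w\|_{4/\delta}^2\le C\delta^{-1}(1+I)$. Together with \eqref{tail} and \eqref{g}, this gives
\[
I\le Ck+\frac{C_2}{\delta}\,d^{-4\delta}\exp\big(-c_2\delta\log^2k\big)\,(1+I),
\]
with constants $C_2\ge1$ and $c_2>0$. We choose $k$ so that the factor in front of $1+I$ equals $\frac12$, that is
\[
c_2\log^2k=\frac1\delta\log\frac{2C_2}{\delta}+4\log\frac1d .
\]
By \eqref{delta}, $\log k\le C\sqrt{L\log(eL)}+\log(1/d)$. Absorbing the last term, we obtain
\begin{equation}\label{Ibound}
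1+I\le\frac Cd\exp\Big(C\sqrt{L\log(eL)}\Big).
\end{equation}

\medskip
\noindent\textit{Step 2. Hole filling.}
We use Widman's device \cite{Widman}; see \cite{FrS1} for a related argument at nearly linear growth. Fix $x_0\in\T$, and for $j\ge0$ put
\[
Q^j=Q_{2^{-j}}(x_0),\qquad A^j=Q^j\setminus\overline{Q^{j+1}},\qquad I_j=\int_{Q^j}a(|Du|)|\nabla Du|^2\dx .
\]
Thus $I_0=I$. Write $u=\nabla^\perp\psi=(-\partial_2\psi,\partial_1\psi)$. Take $\eta\in C_0^\infty(Q^j)$ with $\eta=1$ on $Q^{j+1}$ and $|\nabla^l\eta|\le C2^{jl}$ for $l=0,1,2$. By Poincar\'e's inequality on $A^j$, for $s=1,2$ there is an affine function $P_s$ such that
\[
4^j\|\partial_s\psi-P_s\|_{L^2(A^j)}+2^j\|\nabla(\partial_s\psi-P_s)\|_{L^2(A^j)}\le C\|\nabla^2u\|_{L^2(A^j)} .
\]
The field $\varphi_s=\nabla^\perp\big(\eta(\partial_s\psi-P_s)\big)$ is divergence free and supported in $Q^j$. It differs from $\partial_su$ by a constant on $Q^{j+1}$, and $\|\nabla\varphi_s\|_{L^2(A^j)}\le C\|\nabla Du\|_{L^2(A^j)}$. Testing \eqref{stokes} with $-\partial_s\varphi_s$ gives
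\[
\int\partial_s\big(S(Du)\big):D\varphi_s\dx=-\int g\cdot\partial_s\varphi_s\dx .
\]
We sum over $s$ and use (S2) on $Q^{j+1}$, to find
\[
I_{j+1}\le C\|\nabla(S(Du))\|_{L^2(A^j)}\|\nabla Du\|_{L^2(A^j)}+C\|g\|_{L^2(Q^j)}\|\nabla Du\|_{L^2(Q^j)} .
\]
By (S3) and \eqref{propa},
\[
|\nabla(S(Du))|^2\le CL^2\,a(|Du|)|\nabla Du|^2,\qquad|\nabla Du|^2\le CM\,a(|Du|)|\nabla Du|^2 .
\]
By \eqref{g} and H\"older's inequality, $\|g\|_{L^2(Q^j)}\le Cd^{-1}2^{-j\delta}$. Therefore
\[
I_{j+1}\le K(I_j-I_{j+1})+K\,2^{-j\delta}\,\Gamma,\qquad\text{where}\quad K=C_3LM^{1/2},\quad\Gamma=\frac{1+I}{d}.
\]
We enlarge the constant $C_3$ so that $K\ge2/\delta$. Then $\vartheta=K/(K+1)$ satisfies $2^{-\delta}\le\vartheta\le e^{-1/(2K)}$, and we get $I_{j+1}\le\vartheta(I_j+\vartheta^j\Gamma)$. By induction,
\begin{equation}\label{morrey}
I_j\le(j+1)\,\vartheta^j\,\Gamma\le CK\Gamma e^{-j/(4K)}\qquad\text{for every }j\ge0 .
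\end{equation}

\medskip
\noindent\textit{Step 3. The pointwise bound.}
By Poincar\'e's inequality and \eqref{gradw}, the averages of $w$ on $Q^j$ and on $Q^{j+1}$ differ by at most $CI_j^{1/2}$. For $n\ge1$, estimate \eqref{four2} with $i=0$ gives $\|w_{2^{-n}}\|_\infty\le C+C\sqrt{nI}$. Since $w$ is continuous, \eqref{morrey} implies
\[
w(x_0)\le\|w_{2^{-n}}\|_\infty+C\sum_{j\ge n}I_j^{1/2}\le C\,\Gamma^{1/2}\Big(\sqrt n+K^{3/2}e^{-n/(8K)}\Big).
\]
With $n=\lceil12K\log K\rceil$ we obtain $V(x_0)\le C\Gamma K\log K$. As $x_0$ and $t_0$ are arbitrary, \eqref{Ibound} gives
\begin{equation}\label{almost}
\sup_{t_2\le t\le T}\|V(t)\|_\infty\le\frac C{d^2}\,M^{1/2}\,L\log(e+M)\exp\Big(C\sqrt{L\log(eL)}\Big).
\end{equation}

\medskip
\noindent\textit{Step 4. Reabsorption.}
Recall that $L=\log^\kappa(e+M)$ with $\kappa<2$. Hence $\sqrt{L\log(eL)}=o(\log M)$ as $M\to\infty$, and the right hand side of \eqref{almost} is at most $Cd^{-2}M^{3/4}$. By Young's inequality,
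\[
\sup_{t_2\le t\le T}\|V(t)\|_\infty\le\frac12\sup_{t_1\le t\le T}\|V(t)\|_\infty+\frac C{(t_2-t_1)^8}
\]
whenever $\tau\le t_1<t_2\le2\tau$. Lemma \ref{iter} yields $V\le C$ on $\T\times[2\tau,T]$.

Finally, if $3\tau\le t_0\le T$, we use \eqref{Ibound} and \eqref{morrey} once more, with $t_1=2\tau$ and $t_2=3\tau$. Now $M$, $K$ and $\Gamma$ are bounded by $C$, and so
\[
\int_{Q_{2^{-j}}(x_0)}|\nabla^2u(x,t_0)|^2\dx\le Ce^{-cj}\qquad\text{for all }x_0\in\T,\ j\ge0 .
\]
Morrey's Dirichlet growth theorem gives the H\"older estimate.
\end{proof}

\section{The approximation}\label{sec7}

Two more lemmas are needed to deduce Theorem \ref{main}. The first gives uniqueness.

\begin{lemma}\label{unique}
Assume {\rm (S1)--(S4)}. Let $u$ and $\tilde u$ be weak solutions on $[0,T]$ with the same initial velocity and the same force. If $Du\in L^3(\T\times(0,T))$, then $u=\tilde u$.
\end{lemma}

\begin{proof}
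By (S4), the time derivatives of both solutions belong to $L^\infty(0,T;(W^{1,2}_\sigma)^*)$. Hence $z=\tilde u-u$ is an admissible test function. With $U=1+|Du|+|D\tilde u|$ and $V=1+|Du|$, (S2) and \eqref{split} give
\[
\frac12\frac{\mathrm d}{\mathrm dt}\|z\|_2^2+\lambda\int\frac{|Dz|^2}{U}\dx\le\int V|z|^2\dx\le\varepsilon\|z\|_4^2+\varepsilon^{-2}\|V\|_3^3\|z\|_2^2 .
\]
Since $U\in L^\infty(0,T;L^2)$, \eqref{korn} allows us to absorb the first term on the right when $\varepsilon$ is small. Gronwall's lemma gives $z=0$.
\end{proof}

The second lemma is a standard energy estimate, which we include for completeness. Let $\Pi_n$ be the orthogonal projection of $L^2$ onto the fields of $W^{1,2}_\sigma$ whose Fourier coefficients vanish for $|\nu|>n$. The Galerkin system associated with \eqref{NS} is
\begin{equation}\label{galerkin}
u_t=\Pi_n\big(\dive(S(Du)-u\otimes u)+f\big),\qquad u(0)=\Pi_nu_0 .
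\end{equation}

\begin{lemma}\label{high}
Let $S$ be smooth and satisfy {\rm (S1)} and {\rm (S2)}. Let $u$ be a smooth solution with zero mean of \eqref{NS} or of \eqref{galerkin}, and let $m\ge2$, $\beta\in(0,1)$ and $R\ge1$. At every time $t\le T$ at which $\|\nabla u\|_{C^{0,\beta}}\le R$, the function $y_m=\|\nabla^mu\|_2^2$ satisfies
\begin{equation}\label{ode}
y_m'+c\,y_m^{\frac m{m-1}}\le C,
\end{equation}
with constants that depend only on $m,\beta,R,S,f$ and $T$.
\end{lemma}

\begin{proof}
Put $X=\|\nabla^{m+1}u\|_2$, and let $\partial^\gamma$ be a derivative of order $m$. The difference $\partial^\gamma(S(Du))-S'(Du)\partial^\gamma Du$ is bounded by a finite sum of products
\[
C\prod_{l=1}^{h}|\nabla^{m_l}Du|,\qquad1\le m_l\le m-1,\qquad\sum_lm_l=m .
\]
Given $\varepsilon\in(0,1)$, mollification lets us write $Du=Z_1+Z_2$, with $\|Z_1\|_{C^m}\le C_\varepsilon$, $\|Z_2\|_\infty\le\varepsilon$ and $\|\nabla^mZ_2\|_2\le2X$. For $1\le i\le m-1$, the Gagliardo--Nirenberg inequality gives
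\[
\|\nabla^iDu\|_{2m/i}\le C\varepsilon^{1-\frac im}X^{\frac im}+C_\varepsilon\le\big(C\varepsilon^{\frac1m}X+C_\varepsilon\big)^{\frac im}.
\]
By H\"older's inequality, each product has $L^2$ norm at most $C\varepsilon^{1/m}X+C_\varepsilon$. Furthermore,
\begin{equation}\label{interp}
\|\nabla^mu\|_2\le\|\nabla u\|_2^{\frac1m}X^{1-\frac1m},
\end{equation}
so that $\|\nabla^m(u\otimes u)\|_2\le C\|u\|_\infty\|\nabla^mu\|_2\le\varepsilon X+C_\varepsilon$. We apply $\partial^\gamma$ to the equation, test with $\partial^\gamma u$ and sum over all the derivatives of order $m$. Since $\|\nabla^mDu\|_2^2=X^2/2$, we get
\[
\tfrac12y_m'+\tfrac12a(R)X^2\le\big(C\varepsilon^{\frac1m}X+C_\varepsilon\big)X .
\]
We fix a small $\varepsilon$ and conclude by \eqref{interp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\textit{Step 1. Smooth law and smooth initial velocity.}
Fix $T>0$ and recall that $W^{3,2}\subset C^{1,1/2}$. By \eqref{ode}, a solution of \eqref{galerkin} satisfies $y_3'\le C$ as long as $y_3\le\|\nabla^3u_0\|_2^2+1$. So this last bound holds on a time interval whose length depends only on $S$, $f$, $T$ and $\|\nabla^3u_0\|_2$. On that interval \eqref{ode} bounds every $y_m$ uniformly in $n$, and the equation bounds all the time derivatives. A subsequence therefore converges to a smooth solution of \eqref{NS}, which is unique by Lemma \ref{unique}.

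Suppose that the maximal time $T_*$ of smooth existence were finite. We apply Theorem \ref{apriori} on the intervals $[0,T']$ with $T_*/2\le T'<T_*$, and find that $\|\nabla u(t)\|_{C^{0,\beta}}$ is bounded on $[T_*/2,T_*)$. By \eqref{ode}, so is $y_3$. The solution can then be restarted from times close to $T_*$ for a fixed length of time, a contradiction. Hence the solution is smooth for all $t\ge0$.

\medskip
\noindent\textit{Step 2. The general case.}
If $S$ is smooth we put $S_n=S$. Otherwise we put $S_n=S*\varrho_n-(S*\varrho_n)(0)$, where $\varrho_n$ is a standard mollifier on $\Sym$ of radius $1/n$. Then $S_n\to S$ locally uniformly. By (S1), the values of $a$ at two points at distance at most $1$ differ at most by a factor $2$. Thus $S_n$ satisfies (S2) and (S3), with $a$ replaced by $a/2$ and $\Lambda$ by $C(\lambda)\Lambda$. It also satisfies (S4). For $|\xi|\le1$ this follows from (S3) and $S_n(0)=0$. For $|\xi|\ge1$ it follows from (S4) for $S$, since there $|\xi|a(|\xi|)\ge\lambda/2$.

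Let $u^n$ be the global smooth solution of \eqref{NS} with law $S_n$ and initial velocity $\Pi_nu_0$. By \eqref{en1} and (S4), for every $T$ the sequence $u^n$ is bounded in $L^\infty(0,T;W^{1,2}_\sigma)$, and $u^n_t$ is bounded in $L^\infty(0,T;(W^{1,2}_\sigma)^*)$. So a subsequence converges in $C([0,T];L^2)$, for every $T$, to a field $u$ with $u(0)=u_0$. By Theorem \ref{apriori}, the $u^n$ satisfy \eqref{estmain} uniformly in $n$. By interpolation, $\nabla u^n\to\nabla u$ locally uniformly in $\T\times(0,\infty)$.

It follows that $u$ is a weak solution and satisfies \eqref{estmain}. By \eqref{en1} and Fatou's lemma, $Du\in L^3(\T\times(0,T))$ for every $T$. Lemma \ref{unique} then shows that $u$ is the only weak solution. By \eqref{en2}, $u$ is Lipschitz continuous from $[\tau,T]$ into $L^2$. Interpolating with \eqref{estmain}, we see that $\nabla u$ is H\"older continuous in time as well.

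\medskip
\noindent\textit{Step 3. Proof of {\rm (i)} and {\rm (ii)}.}
Let $S$ be smooth. On $[\tau,T]$ the $u^n$ satisfy \eqref{ode} uniformly in $n$. By comparison for this differential inequality,
\[
\|\nabla^mu^n(t)\|_2^2\le C\big(1+(t-\tau)^{1-m}\big)\qquad\text{for }\tau<t\le T,\ m\ge2 .
\]
The equation bounds the time derivatives, so $u\in C^\infty(\T\times(0,\infty))$. If $u_0$ is smooth, then $u$ coincides with the solution of Step 1. This proves (i).

Let $f=0$. By \eqref{enstrophy}, $\|\nabla u^n(t)\|_2\le\|\nabla u_0\|_2$ for all $t$. Applying Theorem \ref{apriori} on every interval $[t,t+3]$, with $\tau=1/3$, we find that $\|\nabla u(t)\|_{C^{0,\beta}}\le R$ for all $t\ge1$, with some constants $R$ and $\beta$. For these times, (S2) and the inequalities of Korn and Poincar\'e give
\[
\frac12\frac{\mathrm d}{\mathrm dt}\|u\|_2^2=-\int S(Du):Du\dx\le-a(R)\|Du\|_2^2\le-c\|u\|_2^2 .
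\]
Thus $\|u(t)\|_2$ decays exponentially, and (ii) follows by interpolation with the H\"older bound.
\end{proof}

\end{document}
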